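\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cZ}{{\mathcal Z}}
\def\C{{\mathbb C}}
\def\K{{\mathbb K}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\vb{\mathbf{b}}
\def\vc{\mathbf{c}}
\def\vm{\mathbf{m}}
\def\vp{\mathbf{p}}
\def\vr{\mathbf{r}}
\def\vu{\mathbf{u}}
\def\vv{\mathbf{v}}
\def\vx{\mathbf{x}}
\def\vy{\mathbf{y}}
\def\vz{\mathbf{z}}

\begin{document}

\title[Matrices with a given characteristic polynomial]
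{Short proofs of uniform bounds for integer matrices with a given
characteristic polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof that, uniformly over $f\in\Z[X]$, at most
$H^{(n-1)^2+o(1)}$ integer $n\times n$ matrices with entries in $[-H,H]$
have characteristic polynomial $f$. This contains the bounds of
P.~Habegger, A.~Ostafe and I.~E.~Shparlinski (2022) for this problem.
One argument covers every $n\ge 2$, and it needs only linear algebra and
the divisor bound for algebraic integers.

By a second, independent and somewhat longer argument, we obtain the
optimal bound $H^{n(n-1)/2+o(1)}$, which these authors conjectured.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Set-up and motivation}
Fix an integer $n\ge 2$. Let $\cM_n(\Z;H)$ be the set of $n\times n$
matrices with entries in $\Z\cap[-H,H]$. Given a monic $f\in\Z[X]$ of
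degree $n$, put
\[
R_n(H;f)=\#\{A\in\cM_n(\Z;H):~\det(XI_n-A)=f\}.
\]
We look for upper bounds on $R_n(H;f)$ which do not depend on $f$.
Such bounds are needed whenever $f$ varies with $H$, as it does in the
study of multiplicatively dependent matrices in~\cite{HOS}.

\subsection{Matrices with a given characteristic polynomial}
The case of a fixed $f$ is well understood. For irreducible $f$, the
asymptotic formula of Eskin, Mozes and Shah~\cite{EMS} shows that the
order of growth is $H^{n(n-1)/2}$. Each further irreducible factor
contributes a factor $\log H$, see Luo, Song and Zeng~\cite{LSZ} and the
references there.

To measure what is true uniformly, Habegger, Ostafe and
Shparlinski~\cite{HOS} introduced the largest exponent $\gamma_n$ for which
\[
\max_f R_n(H;f)\le H^{n^2-n-\gamma_n+o(1)},\qquad H\to\infty.
\]
The coefficient of $X^{n-i}$ in $\det(XI_n-A)$ is $O(H^i)$, so only
$O(H^{n(n+1)/2})$ polynomials occur. As they observed, the pigeonhole
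principle then gives
\begin{equation}
\label{eq:pigeon}
\gamma_n\le n(n-1)/2,
\end{equation}
and~\cite[Conjecture~1.1]{HOS} predicts equality. Their main
result~\cite[Theorems~2.1 and~2.2]{HOS} is that
\begin{equation}
\label{eq:HOS}
\gamma_2=1,\qquad \gamma_3\ge 2,\qquad \gamma_n\ge 1\quad (n\ge 4).
\end{equation}

The three parts of~\eqref{eq:HOS} have three different proofs
in~\cite{HOS}. The case $n=2$ follows quickly from the divisor bound.
The case $n=3$ is a long case analysis, based on explicit polynomial
identities and lattice point counting. For $n\ge4$ the proof uses
elimination theory and the irreducibility of the variety of matrices with
characteristic polynomial $f$, which is derived from the Lang--Weil
estimate and a formula of Reiner.

More recently, Browning, Gundlach and Sawin~\cite{BGS} have
improved~\eqref{eq:HOS} for all $n\ge 4$ by Fourier analysis, and
Habegger~\cite{Hab} has shown that $R_3(H;f)\ll H^3(\log H)^6$. To our
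knowledge, the conjecture has remained open for $n\ge4$.

\subsection{Notation and conventions}
Throughout, $H\ge 2$. The constants implied by $O$, $\ll$ and $\gg$, and
the rate of decay of every $o(1)$, depend on $n$ alone. In particular,
they never depend on $f$ or on a number field. We use the classical
estimate $\tau(N)=N^{o(1)}$ for the number of divisors of $N$.

The transpose of $A$ is $A^t$. We write $\|\cdot\|$ for the Euclidean
norm of a vector and for the operator norm of a matrix. The adjugate of a
$1\times1$ matrix is $1$.

\section{Main results}

\subsection{One argument for all dimensions}
Our main purpose is to give a simple proof of the following bound.

\begin{thm}
\label{thm:short}
For every $n\ge2$, uniformly over $f$, we have
\[
R_n(H;f)\le H^{(n-1)^2+o(1)}.
\]
That is, $\gamma_n\ge n-1$.
\end{thm}

Since $\gamma_2\le1$ by~\eqref{eq:pigeon}, Theorem~\ref{thm:short}
contains all of~\eqref{eq:HOS}. Its complete proof is in
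Sections~\ref{sec:nt}--\ref{sec:short} and uses no result of~\cite{HOS}.

The idea is to fix the upper left $(n-1)\times(n-1)$ block of $A$. Each
eigenvalue of this block then prescribes the product of two linear forms,
one in the last row of $A$ and one in the last column. The divisor bound
leaves $H^{o(1)}$ possibilities for the factors. A preliminary conjugation
removes all degenerate cases at once.

\begin{rem}
For $n=2$ this is essentially the argument of~\cite[Section~5.1]{HOS},
and the divisor bound also drives the other cases in~\cite{HOS}.
Describing a bordered matrix through the eigenvalues of its block is
classical; it underlies the Gelfand--Zeitlin theory of Kostant and
Wallach~\cite{KW}, for example. We know~\cite{BGS,Hab} only through
excerpts and the account in~\cite{LSZ}, and we make no claim of priority
for the exponent $(n-1)^2$. The point of Theorem~\ref{thm:short} is its
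proof.
\end{rem}

\subsection{The optimal exponent}
With some geometry of numbers we can go further and
establish~\cite[Conjecture~1.1]{HOS}.

\begin{thm}
\label{thm:sharp}
For every $n\ge2$, uniformly over $f$, we have
\[
R_n(H;f)\le H^{n(n-1)/2+o(1)}.
\]
That is, $\gamma_n=n(n-1)/2$.
\end{thm}

The proof occupies Section~\ref{sec:sharp}. It is independent of
Sections~\ref{sec:nt}--\ref{sec:short}, and a reader who only
wants~\eqref{eq:HOS} may omit it.

\begin{rem}
Averaging over nearby lattices and unfolding, as we do in
Section~\ref{sec:sharp}, is a standard device in counting problems,
see~\cite{DRS,EMS}. Our reduced Hessenberg matrices play the role of the
ideals of $\Z[X]/(f)$ in the correspondence of Latimer and
MacDuffee~\cite{LM}. Recovering one row of a matrix from its
characteristic polynomial is also an ingredient
of~\cite[Sections~5.2 and~6.1]{HOS}.
\end{rem}

\section{Number theory background}
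\label{sec:nt}

We need the divisor bound in a form which is uniform over number fields.
Estimates of this kind are well known, see for instance~\cite{Chang}, and
the proof takes a few lines. The {\it size\/} of an algebraic number is
the largest absolute value of its conjugates.

\begin{lemma}
\label{lem:div}
Let $\K$ be a number field of degree at most $n$ with ring of integers
$\cO$, and let $V\ge2$. A non-zero $\alpha\in\cO$ of size at most $V$ has
at most $V^{o(1)}$ divisors $\xi\in\cO$ of size at most $V$.
\end{lemma}

\begin{proof}
Let $N\le V^n$ be the absolute value of the norm of $\alpha$. The ideal
$\xi\cO$ divides $N\cO$. Each rational prime is a product of at most $n$
prime ideals, so there are at most $\tau(N)^n\le V^{o(1)}$ possibilities
for $\xi\cO$.

The norm of $\xi$ is a non-zero integer, so
$V^{-n}\le|\sigma(\xi)|\le V$ for every embedding $\sigma\colon\K\to\C$.
Hence the vector $(\lfloor\log_2|\sigma(\xi)|\rfloor)_\sigma$ takes
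$O((\log V)^n)$ values. If two divisors give the same ideal and the same
vector, their ratio is an algebraic integer of degree at most $n$ and size
at most $2$. There are $O(1)$ such numbers, since their minimal
polynomials have bounded coefficients.
\end{proof}

\section{Preliminaries on matrices}
\label{sec:mat}

\subsection{Good matrices}
Let $A$ be a rational $n\times n$ matrix whose minimal polynomial $\mu$
has degree $m$. Write
$\mu(X)-\mu(Y)=(X-Y)\sum_{k=0}^{m-1}\mu_k(X)Y^k$, so that $\mu_k$ is monic
of degree $m-1-k$. Substituting $Y=A$, we see that
\begin{equation}
\label{eq:P}
P(X)=\mu(X)(XI_n-A)^{-1}=\sum_{k=0}^{m-1}\mu_k(X)A^k
\end{equation}
has polynomial entries. Its lower right entry $h$ is monic of degree
$m-1$.

We call $A$ {\it good\/} if $h$ is squarefree and coprime to $\mu$.
A non-zero scalar multiple of a good matrix is good, as the roots of $h$
and $\mu$ are rescaled together.

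\begin{lemma}
\label{lem:good}
For every rational $n\times n$ matrix $A$ there is a non-singular
$T\in\cM_n(\Z;3n^2)$ such that $T^{-1}AT$ is good.
\end{lemma}

\begin{proof}
If $m=1$, then $h=1$ and $A$ is good. Let $m\ge 2$. For $T\in\GL_n(\Q)$,
the polynomial $h$ attached to $T^{-1}AT$ is
\[
h_T=\mu_0+\sum_{k=1}^{m-1}(\vy^tA^k\vx)\,\mu_k,
\]
where $\vx$ is the last column of $T$ and $\vy^t$ is the last row of
$T^{-1}$. Every pair $\vx,\vy\in\Q^n$ with $\vy^t\vx=1$ arises in this
way: take a basis of $\vy^\perp$ for the other columns of $T$.

By the rational canonical form, we can choose $\vx$ with
$\vx,A\vx,\ldots,A^{m-1}\vx$ linearly independent. Varying $\vy$, we can
then make $h_T$ any monic rational polynomial of degree $m-1$. Hence
\[
F(T)=(\det T)^{3m-2}\Res(h_T,h_T'\mu)
\]
is not identically zero. The resultant is a determinant of order $3m-3$,
whose entries become polynomials of degree at most $n$ in the entries of
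$T$ after multiplication by $\det T$. So $F$ is a polynomial of degree at
most $3n^2$, divisible by $\det T$. It cannot vanish on the whole grid
$\cM_n(\Z;3n^2)$, and any $T$ in this grid with $F(T)\ne0$ is as required.
\end{proof}

\subsection{Recovering the last row and column}
Suppose that $A$ has characteristic polynomial $f$, and write
\begin{equation}
\label{eq:block}
A=\begin{pmatrix}B&\vu\\ \vv^t&a\end{pmatrix}
\end{equation}
with $B$ of order $n-1$. Let $g(X)$ and $E(X)$ be the determinant and the
adjugate of $XI_{n-1}-B$. Expansion along the last row and column gives
\begin{equation}
\label{eq:border}
f(X)=(X-a)g(X)-\vv^tE(X)\vu.
\end{equation}
Note that $g$, $E$ and the set
\[
\cZ=\{\beta\in\C:~g(\beta)=0,\ f(\beta)\ne0\}
\]
depend only on $B$ and $f$.

\begin{lemma}
\label{lem:recover}
If $A$ is good, then every $\beta\in\cZ$ is a simple root of $g$, and
\[
\vu=\sum_{\beta\in\cZ}\frac{E(\beta)\vu}{g'(\beta)},
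\qquad
\vv^t=\sum_{\beta\in\cZ}\frac{\vv^tE(\beta)}{g'(\beta)}.
\]
\end{lemma}

\begin{proof}
Cramer's rule and~\eqref{eq:P} give $h/\mu=g/f$, that is,
$g=h\cdot(f/\mu)$. Recall that $\mu$ divides $f$ and has the same roots.
Since $A$ is good, it follows that $\cZ$ is the set of roots of $h$ and
that these are simple roots of $g$.

Let $\vp(X)$ consist of the first $n-1$ entries of the last column of
$P(X)$. From $(XI_n-A)P(X)=\mu(X)I_n$ we get
$(XI_{n-1}-B)\vp(X)=h(X)\vu$. Thus
\[
\frac{E(X)\vu}{g(X)}=(XI_{n-1}-B)^{-1}\vu=\frac{\vp(X)}{h(X)}
\]
has no poles outside $\cZ$. Its expansion at infinity is
$\vu X^{-1}+B\vu X^{-2}+\cdots$, so its residues add up to $\vu$. This is
the first formula. The second is the first applied to $A^t$, which has
the same $\mu$ and $h$.
\end{proof}

\section{Proof of Theorem~\ref{thm:short}}
\label{sec:short}

Let $T\in\cM_n(\Z;3n^2)$ have determinant $\delta\ne0$. The injective map
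$A\mapsto\delta T^{-1}AT$ sends the matrices counted by $R_n(H;f)$ to
integer matrices with entries $O(H)$ and characteristic polynomial
$\delta^nf(X/\delta)$. By Lemma~\ref{lem:good}, each $A$ has a good image
under one of these $O(1)$ maps. It is therefore enough to prove the bound,
uniformly over $f$, for good matrices. We may assume that the coefficients
of $f$ are $O(H^n)$, as otherwise there is nothing to count.

Fix the block $B$ in~\eqref{eq:block}, in one of $O(H^{(n-1)^2})$ ways.
The trace then determines $a$. It remains to show that there are at most
$H^{o(1)}$ choices for $(\vu,\vv)$.

Let $\beta\in\cZ$. By Lemma~\ref{lem:recover} it is a simple eigenvalue of
$B$, so $E(\beta)$ has rank one. Fix a non-zero entry $e$ of $E(\beta)$,
and let $\vc$ and $\vr^t$ be the column and the row containing it. These
are independent of $\vu$ and $\vv$, and $eE(\beta)=\vc\,\vr^t$. Putting
$X=\beta$ in~\eqref{eq:border}, we obtain
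\[
(\vv^t\vc)(\vr^t\vu)=-ef(\beta)\ne0.
\]
The conjugates of $\beta$ are eigenvalues of $B$ and so are $O(H)$. Hence
both factors, and their product, are algebraic integers of $\Q(\beta)$ of
size at most $H^{O(1)}$. By Lemma~\ref{lem:div}, each factor takes at most
$H^{o(1)}$ values. The same is then true of the vectors
\[
E(\beta)\vu=e^{-1}(\vr^t\vu)\,\vc
\qquad\text{and}\qquad
\vv^tE(\beta)=e^{-1}(\vv^t\vc)\,\vr^t.
\]
By Lemma~\ref{lem:recover}, these vectors, for the at most $n-1$ elements
$\beta\in\cZ$, determine $\vu$ and $\vv$. This proves
Theorem~\ref{thm:short}, and with it~\eqref{eq:HOS}. \qed

\section{Proof of Theorem~\ref{thm:sharp}}
\label{sec:sharp}

\subsection{Preliminary discussion}
We use three standard facts.

First, Gram--Schmidt orthogonalisation writes each $Y\in\GL_n(\R)$
uniquely as $Y=QDU$, with $Q$ orthogonal, $D=\diag(t_1,\ldots,t_n)$,
$t_i>0$, and $U=(u_{ij})$ upper triangular with unit diagonal. The Haar
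measure of $\GL_n(\R)$, which is both left and right invariant, is
\begin{equation}
\label{eq:Haar}
dY=\Bigl(\prod_{i<j}\frac{t_i}{t_j}\Bigr)\,dQ\,
\prod_{i}\frac{dt_i}{t_i}\,dU,
\qquad dU=\prod_{i<j}du_{ij},
\end{equation}
where $dQ$ is the Haar probability measure of the orthogonal group,
see~\cite[Proposition~8.43]{Knapp}.

Second, for every $\varepsilon>0$, with $p$ running over primes,
\[
\sum_{d\le V}\prod_{p\mid d}\frac{2^n}{p}
\le \sum_{d\ge1}\Bigl(\frac Vd\Bigr)^{\varepsilon}
\prod_{p\mid d}\frac{2^n}{p}
= V^\varepsilon\prod_p\Bigl(1+\frac{2^n}{p(p^\varepsilon-1)}\Bigr).
\]
The last product converges, and so
\begin{equation}
\label{eq:Rankin}
\sum_{d\le V}\prod_{p\mid d}\frac{2^n}{p}\le V^{o(1)}.
\end{equation}

The third fact comes from the geometry of numbers.

\begin{lemma}
\label{lem:dual}
Let $r\le n$ and let $L\in\GL_r(\R)$ satisfy $\|L\vx\|\ge1$ for all
non-zero $\vx\in\Z^r$. Then any ball of radius $1$ contains $O(|\det L|)$
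points of the lattice of row vectors $\Z^rL^{-1}$.
\end{lemma}

\begin{proof}
This lattice is dual to $L\Z^r$. By Mahler's transference
theorem~\cite[Chapter~VIII]{Cas}, the first minimum of a lattice of rank
$r$ times the last minimum of its dual is at most $r!$. So $\Z^rL^{-1}$
has $r$ independent vectors of length $O(1)$. Its Voronoi cells therefore
have diameter $O(1)$. They do not overlap and have volume $1/|\det L|$,
and the result follows.
\end{proof}

\subsection{Reduction to Hessenberg form}
For an $n\times n$ matrix $M$, let $M^{(i)}$ be the submatrix formed by
the rows and columns $i,\ldots,n$. Given $Y=QDU$, put
\[
L_i=t_i^{-1}(DU)^{(i)},\qquad\text{so that}\qquad
\det L_i=\prod_{j>i}\frac{t_j}{t_i}.
\]
Project the lattice $Y\Z^n$ onto the orthogonal complement of the first
$i-1$ columns of $Y$. The image is isometric to $t_iL_i\Z^{n-i+1}$, and
the image of the $i$-th column has length $t_i$.

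A matrix $M=(m_{ij})$ is {\it Hessenberg\/} if $m_{ij}=0$ for $i>j+1$. In
this case we write $d_i=m_{i,i-1}$ for $i\ge2$, and $d_1=0$. The matrix
\begin{equation}
\label{eq:Z}
Z=(z_{ij})=(DU)M(DU)^{-1}
\end{equation}
is then also Hessenberg, with $z_{i,i-1}=d_it_i/t_{i-1}$ and
$\|Z\|=\|YMY^{-1}\|$. In particular,
\begin{equation}
\label{eq:sub}
d_it_i\le\|YMY^{-1}\|\,t_{i-1},\qquad i=2,\ldots,n.
\end{equation}

Let $c$ be a sufficiently large constant depending on $n$. We say that
$(Y,M)$ is {\it reduced\/} if $M$ is an integer Hessenberg matrix with
characteristic polynomial $f$, if $\|YMY^{-1}\|\le4nH$, and if for every
$i$:
\begin{enumerate}
\item[(i)] $d_i\ge0$ and $H^{-c}\le t_i\le H^c$;
\item[(ii)] if $d_i=0$, then $\|L_i\vx\|\ge1$ for all non-zero
$\vx\in\Z^{n-i+1}$;
\item[(iii)] if $d_i>0$, then $0\le m_{ij}<d_i$ for all $j\ge i$;
\item[(iv)] if $d_i=0$ and $i\ge2$, then $0\le u_{i-1,j}<1$ for all
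$j\ge i$.
\end{enumerate}
These conditions do not involve $Q$. Finally, let
\[
\Omega=\{W\in\GL_n(\R):~\|W\|\le2,\ \|W^{-1}\|\le2\}.
\]

\begin{lemma}
\label{lem:reduce}
For every $A$ counted by $R_n(H;f)$ and every $W\in\Omega$, there is
$T\in\GL_n(\Z)$ such that $(WT,T^{-1}AT)$ is reduced.
\end{lemma}

\begin{proof}
The matrix $\widetilde A=WAW^{-1}$ maps the lattice $\Lambda=W\Z^n$ into
itself, and $\|\widetilde A\|\le4nH$. We choose $\vb_1,\ldots,\vb_n$
successively, so that $\vb_1,\ldots,\vb_i$ is a basis of
$\Lambda\cap\cV_i$, where $\cV_i$ is their real span and
$\cV_0=\{\mathbf 0\}$.

Let $\Lambda_i$ be the projection of $\Lambda$ onto $\cV_{i-1}^\perp$. If
$i\ge2$ and $\widetilde A\vb_{i-1}\notin\cV_{i-1}$, write the projection
of $\widetilde A\vb_{i-1}$ as a positive integer $d_i$ times a primitive
vector of $\Lambda_i$. Otherwise put $d_i=0$ and take a shortest non-zero
vector of $\Lambda_i$. In both cases let $\vb_i\in\Lambda$ be a lift of
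the chosen vector.

The matrix $Y$ with columns $\vb_1,\ldots,\vb_n$ equals $WT$ for some
$T\in\GL_n(\Z)$. As $\widetilde A\vb_{i-1}\in d_i\vb_i+\cV_{i-1}$, the
matrix $M=Y^{-1}\widetilde AY=T^{-1}AT$ is Hessenberg with subdiagonal
entries $d_i$. Condition~(ii) holds by construction.

If $d_i=0$, then $t_i\le2$, since $\Lambda$ is generated by vectors of
length at most $2$. If $d_i>0$, then $t_i\le4nHt_{i-1}$
by~\eqref{eq:sub}. So every $t_i$ is $O(H^{n-1})$. As
$t_1\cdots t_n=|\det W|\ge2^{-n}$, condition~(i) follows.

Now, for $i=n,n-1,\ldots,2$ in turn, replace $\vb_j$ by
$\vb_j+x_j\vb_{i-1}$ for all $j\ge i$, where $x_j\in\Z$. This does not
change any $\cV_k$, $t_k$ or $d_k$. It adds $d_ix_j$ to $m_{ij}$ and $x_j$
to $u_{i-1,j}$, so a suitable choice of the $x_j$ gives~(iii) or~(iv) for
the index $i$. It leaves the rows $i+1,\ldots,n$ of $M$ and the rows
$i,\ldots,n$ of $U$ unchanged, so these conditions persist for larger
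indices.
\end{proof}

\subsection{Averaging}
Let $\chi(Y,M)$ be the indicator function of reduced pairs. Since
$A=TMT^{-1}$ is determined by $T$ and $M$, Lemma~\ref{lem:reduce} gives
\[
R_n(H;f)\le\sum_{T\in\GL_n(\Z)}\sum_M\chi(WT,M),\qquad W\in\Omega.
\]
We integrate over $W\in\Omega$ and substitute $Y=WT$. If $\Omega T_1$ and
$\Omega T_2$ meet, then $T_1T_2^{-1}$ is an integer matrix of norm at most
$4$. So each $Y$ lies in $O(1)$ of the sets $\Omega T$. The measure of
$\Omega$ is a positive constant, and hence, by~\eqref{eq:Haar},
\begin{equation}
\label{eq:unfold}
\begin{split}
R_n(H;f)&\ll\int_{\GL_n(\R)}\sum_M\chi(Y,M)\,dY\\
&=\int_{[H^{-c},H^c]^n}J(D)\prod_{i<j}\frac{t_i}{t_j}\,
\prod_i\frac{dt_i}{t_i},
\end{split}
\end{equation}
where
\[
J(D)=\sum_M\int\chi(DU,M)\,dU.
\]

\begin{lemma}
\label{lem:J}
Uniformly over $D$, we have
\[
J(D)\le H^{n(n-1)/2+o(1)}\prod_{i<j}\frac{t_j}{t_i}.
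\]
\end{lemma}

\begin{proof}
The matrix $M$ is block upper triangular, with one diagonal block starting
at each index of $\cS=\{i:~d_i=0\}$. We fix $\cS$ and the characteristic
polynomials of these blocks. As the latter divide $f$, there are $O(1)$
choices. For $i\in\cS$ let $\ell_i$ be the order of the block starting at
$i$, and for $i\notin\cS$ let $\ell_i=0$. Thus $\ell_1+\cdots+\ell_n=n$.

We split the variables into $n$ {\it layers\/}. The $i$-th layer consists
of
\[
d_i,\qquad \vm_i=(m_{ii},\ldots,m_{in}),\qquad
\vu_i=(u_{i-1,i},\ldots,u_{i-1,n}),
\]
with the counting measure on $(d_i,\vm_i)$ and the Lebesgue measure on
$\vu_i$. For $i=1$ we set $\vu_1=\mathbf 0$, with mass one.

Fix the layers $i+1,\ldots,n$, that is, the rows $i+1,\ldots,n$ of $M$ and
the rows $i,\ldots,n$ of $U$. This also fixes $L_i$. Put $r=n-i+1$. We
claim that the values of the $i$-th layer which occur in reduced pairs lie
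in a set of measure at most
\begin{equation}
\label{eq:layer}
H^{r-\ell_i+o(1)}\det L_i .
\end{equation}
This bound does not depend on the fixed layers. So the lemma follows on
integrating over the layers $1,2,\ldots,n$ in this order, because
\[
\sum_{i=1}^n(n-i+1-\ell_i)=n(n-1)/2.
\]

To prove the claim, write~\eqref{eq:Z} as $DUM=ZDU$, compare the entries
$(i,j)$ with $j\ge i$, and divide by $t_i$. We find
\[
m_{ij}+\sum_{k>i}u_{ik}m_{kj}
=d_iu_{i-1,j}+\sum_{k\ge i}z_{ik}\frac{t_k}{t_i}u_{kj}.
\]
In other words, with $\vz=(z_{ii},\ldots,z_{in})$,
\begin{equation}
\label{eq:row}
\vm_i+\vc_i=d_i\vu_i+\vz L_i,\qquad \|\vz\|\le4nH,
\end{equation}
where the vector $\vc_i$ depends only on the fixed layers.

\smallskip
\textbf{Case 1:} $i\notin\cS$.

Here $1\le d_i\le H^{O(1)}$ by~\eqref{eq:sub} and~(i). For given $d_i$ and
$\vm_i$, the relation~\eqref{eq:row} confines $\vu_i$ to an ellipsoid of
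volume $O(d_i^{-r}H^r\det L_i)$.

Let $p$ be a prime divisor of $d_i$. Modulo $p$, the matrix $M$ is block
triangular with lower right block $M^{(i)}$. So the characteristic
polynomial of $M^{(i)}$ reduces to one of the at most $2^n$ monic divisors
of $f$ modulo $p$. Hence the trace of $M^{(i)}$, and with it $m_{ii}$,
lies in one of at most $2^n$ residue classes modulo $p$. By~(iii) and the
Chinese remainder theorem, there are at most
$d_i^{\,r}\prod_{p\mid d_i}(2^n/p)$ choices for $\vm_i$. Multiplying by
the volume and summing over $d_i$ with~\eqref{eq:Rankin}, we
obtain~\eqref{eq:layer}.

\smallskip
\textbf{Case 2:} $i\in\cS$.

Here $d_i=0$, and by~(iv) the vector $\vu_i$ lies in a set of measure one.
It remains to count the vectors $\vm_i$.

Let $C$ be the diagonal block starting at $i$, of order $\ell=\ell_i$.
Its characteristic polynomial and all its rows but the first are fixed.
The subdiagonal entries of $C$ are non-zero, so the cofactors of the first
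row of $XI_\ell-C$ have degrees exactly $\ell-1,\ell-2,\ldots,0$ and are
linearly independent. Hence the first row of $C$ is determined. That is,
the first $\ell$ coordinates of $\vm_i$ are fixed.

By~\eqref{eq:row}, the point $\vm_iL_i^{-1}$ of $\Z^rL_i^{-1}$ thus lies
in the intersection of a fixed ball of radius $4nH$ with a fixed affine
subspace of dimension $r-\ell$. This intersection is covered by
$O(H^{r-\ell})$ balls of radius $1$. By~(ii) and Lemma~\ref{lem:dual},
there are $O(H^{r-\ell}\det L_i)$ choices for $\vm_i$, which again
gives~\eqref{eq:layer}.
\end{proof}

\subsection{Concluding the proof}
We insert Lemma~\ref{lem:J} into~\eqref{eq:unfold}. The two products over
$i<j$ cancel, and we are left with
\[
R_n(H;f)\le H^{n(n-1)/2+o(1)}(2c\log H)^n=H^{n(n-1)/2+o(1)}.
\]
Together with~\eqref{eq:pigeon}, this proves Theorem~\ref{thm:sharp}. \qed

\section{Comments and open questions}

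Several estimates of~\cite{HOS} on multiplicative dependence are stated in
terms of $\gamma_n$, so Theorem~\ref{thm:sharp} can be substituted into
them. For example, \cite[Lemma~4.2]{HOS} now shows that $\cM_n(\Z;H)$
contains at most $H^{(3n^2-n)/2+o(1)}$ multiplicatively dependent pairs of
non-singular matrices. As pointed out there, this exponent is sharp when
$n$ is a value of the Euler function.

The factor $H^{o(1)}$ in Theorem~\ref{thm:sharp} cannot be replaced by a
constant. Indeed, for a fixed $f$ which splits over $\Q$, the order of
$R_n(H;f)$ is $H^{n(n-1)/2}(\log H)^{n-1}$, see~\cite{LSZ}. It would be
interesting to determine the exact order of $\max_f R_n(H;f)$.

\end{document}
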